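\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\JJ}{\mathcal J}
\newcommand{\m}{\mathfrak m}
\newcommand{\df}{\operatorname{def}}

\begin{document}
\title{Frobenius powers of the Jacobian ideal\\ and the singular points of a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an inequality for the total Tjurina number of a complex projective hypersurface with isolated singularities, valid in every dimension and degree. For cuspidal plane curves it gives exactly the constant $(125+\sqrt{73})/432$ that Langer obtained from the orbifold Bogomolov--Miyaoka--Yau inequality. In $\PP^n$, for every $n\geq 3$ and every type of simple singularity, it lowers the leading coefficient of Varchenko's spectral bound by an explicit amount. For nodes this amount is asymptotic to $3/n^2$.

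The proof uses no Hodge theory. It estimates the colength of the Frobenius power of the Jacobian ideal by the Riemann--Roch theorem on a singular curve.
\end{abstract}

\section{Introduction}

Let $X\subset\PP^n$, $n\geq2$, be an integral complex hypersurface of degree $d$ with finite singular locus $\Sigma$. For $n\geq 3$, integrality follows from the finiteness of $\Sigma$. Let $\JJ$ be the ideal sheaf generated by the partial derivatives of an equation $f$ of $X$. For $P\in\Sigma$, put
\[
\tau_P=\ell(\OO_{\PP^n,P}/\JJ_P),\qquad \kappa_P=e(\JJ_P\OO_{X,P}),
\]
where $\ell$ denotes length and $e$ denotes Hilbert--Samuel multiplicity. Thus $\tau_P$ is the Tjurina number. By Teissier~\cite{Te}, $\kappa_P$ is the sum of the Milnor numbers at $P$ of $X$ and of a general hyperplane section through $P$.

Let $T$ be a type of simple singularity, with Milnor number $\mu$ and Coxeter number $h$. Its Tjurina number is $\mu$. Its invariant $\kappa$ is $\mu+1$ for type $A$, and $\mu+2$ for types $D$ and $E$. Its largest spectral number is $\beta=(n+1)/2-1/h$. For a node, $(\mu,\kappa,\beta)=(1,2,n/2)$. We write $N_T(n,d)$ for the largest possible cardinality of $\Sigma$ when all singular points have type $T$. Estimating this number is a classical problem; see \cite{AGV}, \cite{Lab} and \cite{vS}.

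Put $u_+=\max\{u,0\}$. Let $B_m$ be the density of a sum of $m$ independent random variables, each uniformly distributed on $[0,1]$. For $m\geq2$,
\[
B_m(t)=\frac1{(m-1)!}\sum_{i=0}^m(-1)^i\binom mi(t-i)_+^{m-1}.
\]
In 1983 Varchenko~\cite{Va} used the semicontinuity of the spectrum to prove a bound that Arnold had conjectured for nodes. In large degree it takes the following form.

\begin{Theorem}[Varchenko]\label{Var}
For fixed $n$ and $T$,
\[
\mu\,N_T(n,d)\leq B_{n+1}(\beta)\,d^n+O(d^{n-1}).
\]
\end{Theorem}

For curves and surfaces, inequalities of Bogomolov--Miyaoka--Yau type do better. Miyaoka~\cite{Mi} replaced the coefficient $23/48$ for nodal surfaces by $4/9$. For the number of cusps of a plane curve, Theorem~\ref{Var} gives the coefficient $23/72$, while Langer's orbifold inequality~\cite{La1} gives $(125+\sqrt{73})/432$. These inequalities concern the second Chern class, which does not see isolated singular points once $\dim X\geq3$. We know of no published improvement of the leading coefficient in Theorem~\ref{Var} for $n\geq4$.

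\begin{Question}
\begin{enumerate}
\item Does Langer's bound extend to an inequality for isolated singular points in every dimension?
\item Can the coefficient in Theorem~\ref{Var} be lowered by an explicit amount for all $n\geq 3$ and all $T$? For nodes, can the gain decay only polynomially in $n$?
\end{enumerate}
\end{Question}

We answer both questions affirmatively. One more local invariant is needed. A number $\beta>0$ is called a {\em level} of $P\in\Sigma$ if there are a regular system of parameters $z_1,\ldots,z_n$ of $\OO_{\PP^n,P}$ and positive weights $w_1,\ldots,w_n$ such that
\begin{itemize}
\item[(a)] a local equation of $X$ lies in the ideal generated by the monomials in $z$ of weight at least $1$;
\item[(b)] every monomial in $z$ of weight greater than $\beta-\sum w_i$ lies in $\JJ_P$.
\end{itemize}
Every isolated singular point has a level. Both conditions depend only on a finite jet of the $z_i$, so they may be checked in analytic coordinates. If the singularity is weighted homogeneous of degree $1$, the socle of its Milnor algebra has weight $n-2\sum w_i$. Hence its largest spectral number $n-\sum w_i$ is a level.

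We write $|v|$ for the sum of the coordinates of a vector $v$.

\begin{Theorem}\label{main}
Let $X$ be as above, and choose a level $\beta_P$ of each $P\in\Sigma$. Put
\begin{align*}
\Lambda(u)&=\frac1{d^n}\sum_{P\in\Sigma}\kappa_P\min\{(\beta_P-u)_+,1\},\\
E(t)&=\int_{[0,\infty)\times[0,1]^{n-2}}\bigl(\Lambda(|v|)-(t-|v|)_+\bigr)_+\,dv .
\end{align*}
\begin{enumerate}
\item For every real number $t$,
\[
\frac1{d^n}\sum_{P\in\Sigma}\tau_P\leq B_{n+1}(t)+E(t)+E(n+1-t).
\]
\item If every $P$ is a node and $\beta_P=n/2$, the inequality remains true when the cube $[0,1]^{n-2}$ in the definition of $E$ is replaced by
\[
Q_n=\{(a_3,\ldots,a_n)\in[0,1]^{n-2}\mid a_3+\cdots+a_l\leq l/2\ \text{ for }3\leq l\leq n\}.
\]
\end{enumerate}
\end{Theorem}

The next statement covers, in particular, any mixture of simple singularities.

\begin{Corollary}\label{cor}
Suppose that some $\beta\leq(n+1)/2$ is a level of every $P\in\Sigma$. Put $y=d^{-n}\sum\kappa_P$. Then $y<1$, and for every $\epsilon\geq0$,
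\[
\frac1{d^n}\sum_{P\in\Sigma}\tau_P\leq B_{n+1}(\beta-\epsilon)+\frac{y}{2(1-y)}\,\epsilon^2 .
\]
\end{Corollary}

The choice $\epsilon=0$ gives Theorem~\ref{Var}. For cuspidal plane curves, the best choice of $\epsilon$ gives Langer's constant (Example~\ref{cusps}). In higher dimension we obtain the following bound.

\begin{Theorem}\label{gap}
Let $n\geq3$, and let $T$ be a type of simple singularity with invariants $\mu,\kappa,\beta$. Put $V=B_{n+1}(\beta)$ and $V'=B_{n+1}'(\beta)$. Put $\theta=\min\{1,3B_{n-2}(n/2-1)\}$ if $T=A_1$, and $\theta=1$ otherwise.
\begin{enumerate}
\item We have $V'>0$ and $\kappa V<\mu$. For every $d$,
\[
\frac{\mu\,N_T(n,d)}{d^n}\leq V-\frac{V'^2}{2C},
\qquad\text{where }\ C=\frac{V'^2}{V}+\frac{\theta\kappa V}{\mu-\kappa V}.
\]
\item For nodes, as $n\to\infty$,
\[
\sup_d\frac{N_{A_1}(n,d)}{d^n}\leq B_{n+1}(n/2)-\frac{3-o(1)}{n^2}.
\]
\end{enumerate}
\end{Theorem}

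\begin{Remark}
These results do not determine the true leading coefficient of $N_T(n,d)$. A gap remains between them and the constructions of Chmutov~\cite{Ch} and Labs~\cite{Lab}. For nodal surfaces, Theorem~\ref{gap} is weaker than Miyaoka's bound.
\end{Remark}

Hodge theory shows that nodes impose independent conditions on forms of degree roughly $nd/2$ or more; see Dimca~\cite{Di} and Dimca--Saito~\cite{DS}. Our main estimate concerns the Frobenius power $\JJ^{[p]}$. It says that below the corresponding degree, the number of dependent conditions grows at most quadratically. The proof uses the $p$-derivation of $f$ in the sense of Buium~\cite{Bu}, and the two formulas for it that we need are familiar from Deligne--Illusie~\cite{DI}. Hochster and Jeffries~\cite{HJ} also use it alongside the $p$-th powers of the partial derivatives. Liftings modulo $p^2$ were used by Langer~\cite{La2} to prove inequalities of Bogomolov type by a different method.

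The proofs occupy Section~2. Numerical values are given in Section~3.

\section{Proofs of Theorem~\ref{main} and Theorem~\ref{gap}}

We may assume that $\Sigma$ is not empty and is disjoint from the hyperplane $x_0=0$. A form is regarded as a function near $\Sigma$ by setting $x_0=1$. We first choose some auxiliary forms.

\begin{Lemma}\label{general}
There are forms $g_1,\ldots,g_n$ of degree $d$ with the following properties.
\begin{itemize}
\item[(i)] The forms $f,g_1,\ldots,g_n$ generate the ideal sheaf $\JJ$.
\item[(ii)] The scheme $\Gamma$ defined by $f,g_3,\ldots,g_n$ is an integral curve.
\item[(iii)] $\ell(\OO_{\Gamma,P}/(g_2))=\kappa_P$ for every $P\in\Sigma$.
\item[(iv)] At each node, $g_1,\ldots,g_n$ is a regular system of parameters, and the leading principal minors of the Hessian of $f$ in these parameters are units.
\end{itemize}
\end{Lemma}

\begin{proof}
Take general members of the space $U$ spanned by the forms $x_i\,\partial f/\partial x_j$. This space generates $\JJ$ and defines an embedding of $\PP^n\setminus\Sigma$.

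Since $\dim X=n-1$, the $g_i$ have no common zero on $X\setminus\Sigma$. The ideal $\JJ_P\OO_{X,P}$ can be generated by $n$ elements, so $n$ general members of $U$ generate it. This proves (i).

By Bertini's theorem, $\Gamma\setminus\Sigma$ is a smooth irreducible curve. Hence $\Gamma$ is a complete intersection of dimension one. It has neither isolated nor embedded points, so (ii) holds.

The $n-1$ general elements $g_2,\ldots,g_n$ generate a reduction of $\JJ_P\OO_{X,P}$. As $\OO_{X,P}$ is Cohen--Macaulay, (iii) follows.

At a node, $\JJ_P$ is the maximal ideal. The differentials of the $g_i$ are therefore a general basis of the cotangent space, which gives (iv).
\end{proof}

Next we pass to characteristic $p$. At each $P$, fix parameters $z_i$ and weights $w_i$ as in the definition of $\beta_P$. We may take the $z_i$ to be polynomials. In the situation of Theorem~\ref{main}~(2), we take all $w_i=1/2$.

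Choose a finitely generated subring $R\subset\mathbb C$ over which $f$, the $g_i$, the points $P$ and the $z_i$ are defined. After enlarging and localizing $R$, we may assume the following (see \cite{EGA}, \S\S8--9).
\begin{itemize}
\item The ring $R$ is smooth over $\mathbb Z$.
\item The completion of $R[x_1,\ldots,x_n]$ along $P$ is $R[[z]]$, and the expansion of $f$ there contains only monomials of weight at least $1$.
\item In every geometric fibre, the points $P$ are distinct and form the zero set of $\JJ$, the lengths $\tau_P$ are unchanged, and condition (b) and the conclusions of Lemma~\ref{general} hold with the same numbers $\kappa_P$.
\end{itemize}

Let $p$ be a large prime, with $p>\beta_P+1$ for all $P$. Put $K=\overline{\mathbb F}_p$, and let $W$ be the ring of Witt vectors of length two over $K$. There is a homomorphism $R\to K$, and by smoothness it lifts to $R\to W$. We keep our notation for the objects obtained over $K$, and write $\tilde f$ for the image of $f$ over $W$. Put
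\[
S=K[x_0,\ldots,x_n],\qquad L_P=\OO_{\PP^n_K,P}/\JJ_P^{[p]},\qquad L=\prod_{P\in\Sigma}L_P ,
\]
where $\JJ_P^{[p]}$ is generated by the $p$-th powers of the elements of $\JJ_P$. The flatness of the Frobenius map on a regular ring \cite{Ku} gives
\begin{equation}\label{kunz}
\dim_KL=p^n\sum_P\tau_P .
\end{equation}
For $\nu\in\mathbb Z$, let $\df(\nu)$ be the dimension of the cokernel of $S_\nu\to L$.

\begin{Lemma}\label{koszul}
Let $\nu$ and $\nu'$ be integers with $\nu+\nu'=(n+1)(pd-1)$. Then
\[
\dim L\leq\sum_{i=0}^{n+1}(-1)^i\binom{n+1}i\dim S_{\nu-ipd}+\df(\nu)+\df(\nu').
\]
\end{Lemma}

\begin{proof}
The ideal $\mathfrak b=(f^p,g_1^p,\ldots,g_n^p)$ of $S$ defines the finite subscheme $\operatorname{Spec}L$ of $\PP^n_K$. So $\mathfrak b$ has height $n$, and $\dim H^1_{S_+}(S/\mathfrak b)_r=\df(r)$ for every integer $r$.

Let $H_i$ be the Koszul homology of the $n+1$ generators of $\mathfrak b$. By \cite{BH}, \S1.6, we have $H_i=0$ for $i\geq2$, and
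\[
H_1\cong\operatorname{Ext}^n_S(S/\mathfrak b,S)\bigl(-(n+1)pd\bigr).
\]
Graded local duality gives $\dim(H_1)_\nu=\df(\nu')$. The alternating sum in the statement is therefore equal to $\dim(S/\mathfrak b)_\nu-\df(\nu')$. Finally, $S_\nu\to L$ factors through $(S/\mathfrak b)_\nu$, so $\dim L\leq\dim(S/\mathfrak b)_\nu+\df(\nu)$.
\end{proof}

To estimate $\df(\nu)$, we construct forms which behave in $L$ like divided powers of $f$. Let $\sigma$ be the Frobenius automorphism of $W$. Extend it to an endomorphism $\phi$ of $W[x_0,\ldots,x_n]$ by $\phi(x_i)=x_i^p$. Since multiplication by $p$ identifies $S$ with $pW[x_0,\ldots,x_n]$, the equation
\[
p\,\delta=\phi(\tilde f)-\tilde f^{\,p}
\]
defines a form $\delta\in S_{pd}$. For $k=sp+r$ with $0\leq r,s<p$, put
\[
f^{(k)}=\frac{f^r}{r!}\cdot\frac{\delta^s}{s!}\in S_{kd}.
\]
Fix $P\in\Sigma$, and put $m_P=\lfloor p\beta_P\rfloor+1$. Then $m_P\leq p(p-1)$. Let $I_k$ be the ideal of $L_P$ generated by the $f^{(l)}$ with $k\leq l<p^2$. Every $K$-derivation of $\OO_{\PP^n_K,P}$ preserves $\JJ_P^{[p]}$, and so acts on $L_P$.

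\begin{Lemma}\label{local}
The following statements hold in $L_P$.
\begin{itemize}
\item[(i)] $\partial f^{(k)}=f^{(k-1)}\partial f$ for every such derivation $\partial$ and $1\leq k<p^2$.
\item[(ii)] $I_{m_P}=0$.
\item[(iii)] $I_1I_k\subset I_{k+1}$ for $k\geq0$.
\item[(iv)] $\JJ_P^{\,m_P-k}f^{(k)}\subset I_{k+1}$ for $0\leq k\leq m_P$.
\item[(v)] In the situation of Theorem~\ref{main}~(2), let $\m$ be the maximal ideal of $L_P$. For $3\leq l\leq n$,
\[
\m^{\lfloor pl/2\rfloor+1}\subset I_1+(g_{l+1},\ldots,g_n).
\]
\end{itemize}
\end{Lemma}

\begin{proof}
(i) It suffices to treat $\partial=\partial/\partial x_i$ for $1\leq i\leq n$. Differentiating the definition of $\delta$ gives
\[
\partial\delta=x_i^{p-1}(\partial f)^p-f^{p-1}\partial f .
\]
The first term vanishes in $L_P$. As $(p-1)!=-1$ in $K$, we get $\partial\delta=f^{(p-1)}\partial f$. Assertion (i) now follows from the Leibniz rule and the equation $f^p=0$.

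(ii) The map $\phi$ reduces to the $p$-th power map modulo $p$. It therefore preserves the maximal ideal of $W[x_1,\ldots,x_n]$ at $P$, and extends to the completion $W[[z]]$. Write $\phi(z_i)=z_i^p+pc_i$. Let $\tilde f^{\,\sigma}$ be obtained by applying $\sigma$ to the coefficients of the series $\tilde f(z)$. Since $p^2=0$, Taylor's formula gives
\[
\delta=\frac{\tilde f^{\,\sigma}(z_1^p,\ldots,z_n^p)-\tilde f(z)^p}{p}
+\sum_ic_i\Bigl(\frac{\partial f}{\partial z_i}\Bigr)^p
\qquad\text{in }K[[z]].
\]
The sum on the right vanishes in $L_P$. The fraction contains only monomials of weight at least $p$. Thus $f^{(k)}$ is represented in $L_P$ by a series all of whose monomials have weight at least $k$.

Write a monomial as $(z^b)^pz^c$ with $0\leq c_i<p$. If its weight exceeds $p\beta_P$, then the weight of $z^b$ exceeds $\beta_P-\sum w_i$. By condition (b), the monomial vanishes in $L_P$. This proves (ii).

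(iii) We have $I_1=(f,\delta)$. Let $l<m_P$. Then $f\cdot f^{(l)}$ is a scalar multiple of $f^{(l+1)}$ in $L_P$, possibly zero, and $\delta\cdot f^{(l)}$ is a scalar multiple of $f^{(l+p)}$. The remaining $f^{(l)}$ vanish by (ii).

(iv) Let $\mathfrak a_k=\{a\in L_P\mid af^{(k)}\in I_{k+1}\}$. By (ii), $\mathfrak a_{m_P}=L_P$. So it is enough to show that $\JJ_P\mathfrak a_k\subset\mathfrak a_{k-1}$ for $1\leq k\leq m_P$. Let $a\in\mathfrak a_k$. By (i), $\partial I_{k+1}\subset I_k$, and
\[
(a\,\partial f)\,f^{(k-1)}=\partial\bigl(af^{(k)}\bigr)-(\partial a)f^{(k)}\in I_k .
\]
By (iii), $(af)f^{(k-1)}\in I_k$ as well. The ideal $\JJ_P$ is generated by $f$ and its derivatives, so the inclusion follows.

(v) By Lemma~\ref{general}~(iv),
\[
\bar L:=L_P/(g_{l+1},\ldots,g_n)=K[g_1,\ldots,g_l]/(g_1^p,\ldots,g_l^p).
\]
The derivations $\partial/\partial g_i$ with $i\leq l$ act on $\bar L$. By the condition on the Hessian, the corresponding derivatives of $f$ generate the maximal ideal of $\bar L$. The proof of (ii) shows that $f^{(k)}\in\m^{2k}$. Hence $f^{(k)}$ vanishes in $\bar L$ for $k\geq\lfloor pl/2\rfloor+1$. We can now repeat the proof of (iv) in $\bar L$, with $\lfloor pl/2\rfloor+1$ in place of $m_P$. The conclusion for $k=0$ is (v).
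\end{proof}

The curve $\Gamma$ has degree $d^{n-1}$. Its arithmetic genus $\gamma$ depends only on $n$ and $d$.

\begin{Lemma}\label{RR}
For integers $r$ and $j_P\geq0$, the cokernel of
\[
S_r\longrightarrow\prod_P\OO_{\Gamma,P}/(g_2^{j_P})
\]
has dimension at most $\bigl(\sum_Pj_P\kappa_P-d^{n-1}r_+\bigr)_++\gamma$.
\end{Lemma}

\begin{proof}
The target is the ring of functions on an effective Cartier divisor $Z\subset\Gamma$ of degree $\sum j_P\kappa_P$. This settles the case $r<0$.

Let $r\geq0$. Since $\Gamma$ is a complete intersection, $S_r\to H^0(\OO_\Gamma(r))$ is surjective. The cokernel in question therefore embeds in $H^1(\mathcal L)$, where $\mathcal L=\OO_\Gamma(r)(-Z)$. As $\Gamma$ is integral, $h^0(\mathcal L)\leq(\deg\mathcal L+1)_+$. The Riemann--Roch theorem on $\Gamma$ gives
\[
h^1(\mathcal L)=h^0(\mathcal L)-\deg\mathcal L-1+\gamma\leq(-\deg\mathcal L)_++\gamma .\qedhere
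\]
\end{proof}

We now let $p$ tend to infinity. All implied constants are independent of $p$.

\begin{Lemma}\label{defect}
Fix a real number $t$, and let $\nu=tpd+O(1)$. Then
\[
\df(\nu)\leq p^nd^nE(t)+o(p^n).
\]
In the situation of Theorem~\ref{main}~(2), this holds with $E$ defined by means of $Q_n$.
\end{Lemma}

\begin{proof}
Consider the integer vectors
\[
v=(k,a_n,a_{n-1},\ldots,a_3),\qquad 0\leq k<\max_Pm_P,\quad0\leq a_i<p,
\]
in lexicographic order. The form
\[
h_v=f^{(k)}g_n^{a_n}\cdots g_3^{a_3}
\]
has degree $|v|d$. Let $F_v$ be the ideal of $L$ generated by the $h_{v'}$ with $v'\geq v$, and let $F_v^+$ be generated by those with $v'>v$. These ideals form a finite decreasing filtration from $L$ to $0$. By Lemma~\ref{local}~(ii), the component of $F_v^+$ at $P$ contains $I_{k+1}$.

The module $F_v/F_v^+$ is generated by $h_v$. It is killed by $f$, by Lemma~\ref{local}~(iii). It is killed by $g_i$ for $i\geq3$, because $g_ih_v$ is either a later $h_{v'}$ or a multiple of $g_i^p$. Its component at $P$ is killed by $g_2^p$, and also by $g_2^{(m_P-|v|)_+}$, by Lemma~\ref{local}~(ii) and (iv). Hence multiplication by $h_v$ induces a surjection
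\[
\prod_P\OO_{\Gamma,P}/\bigl(g_2^{j_P(v)}\bigr)\longrightarrow F_v/F_v^+,
\qquad j_P(v)=\min\{(m_P-|v|)_+,p\}.
\]

Let $M$ be the image of $S_\nu$ in $L$. Then $M\cap F_v$ contains the image of $h_vS_{\nu-|v|d}$. Lemma~\ref{RR} yields
\begin{align}
\df(\nu)&=\sum_v\dim\frac{F_v}{F_v^++(M\cap F_v)}\notag\\
&\leq\sum_v\Bigl[\Bigl(\sum_Pj_P(v)\kappa_P-d^{n-1}(\nu-|v|d)_+\Bigr)_++\gamma\Bigr].\label{sum}
\end{align}
Uniformly in $v$, the term in square brackets equals
\[
pd^n\bigl(\Lambda(|v|/p)-(t-|v|/p)_+\bigr)_++O(1).
\]
There are $O(p^{n-1})$ vectors $v$, and $\Lambda(u)=0$ for $u\geq\max\beta_P$. So the right side of (\ref{sum}), divided by $p^nd^n$, is a Riemann sum for $E(t)$ up to an error $O(1/p)$. This proves the first assertion.

Now assume that all singular points are nodes, and that $a_3+\cdots+a_l>pl/2$ for some $l$. By Lemma~\ref{local}~(v), at every $P$ we have
\[
g_l^{a_l}\cdots g_3^{a_3}\in I_1+(g_{l+1},\ldots,g_n).
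\]
Multiply this relation by $h'=f^{(k)}g_n^{a_n}\cdots g_{l+1}^{a_{l+1}}$. We have $h'I_1\subset I_{k+1}$. For $i>l$, the product $h'g_i$ is either zero in $L$ or equal to some $h_{v'}$ with $v'>v$. Hence $h_v\in F_v^+$, and $v$ may be omitted from (\ref{sum}). The remaining terms form a Riemann sum over $[0,\infty)\times Q_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Lemma~\ref{koszul} with $\nu=\lfloor tpd\rfloor$. Then $\nu'=(n+1-t)pd+O(1)$. For $r=O(p)$ we have $\dim S_r=(r_+)^n/n!+O(p^{n-1})$. So the alternating sum in that lemma is $p^nd^nB_{n+1}(t)+O(p^{n-1})$. By (\ref{kunz}) and Lemma~\ref{defect},
\[
p^n\sum_P\tau_P\leq p^nd^n\bigl(B_{n+1}(t)+E(t)+E(n+1-t)\bigr)+o(p^n).
\]
Dividing by $p^nd^n$ and letting $p\to\infty$ proves both parts.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take $n-1$ general linear combinations of the partial derivatives of $f$. They cut out on $X$ a finite scheme whose length at $P$ is $\kappa_P$. By B\'ezout's theorem, $\sum\kappa_P\leq d(d-1)^{n-1}$, so $y<1$.

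We have $\Lambda(u)\leq y(\beta-u)_+$. Thus $E(t)=0$ for $t\geq\beta$, and in particular $E(n+1-\beta+\epsilon)=0$. To estimate $E(\beta-\epsilon)$, fix the last $n-2$ coordinates of $v$ and use $j=\beta-|v|$ as the remaining variable. The integrand is at most
\[
\bigl(yj_+-(j-\epsilon)_+\bigr)_+ .
\]
The region under the graph of this function is a triangle with base $\epsilon/(1-y)$ and height $y\epsilon$. Therefore
\begin{equation}\label{triangle}
E(\beta-\epsilon)\leq\frac{y}{2(1-y)}\,\epsilon^2 .
\end{equation}
Now apply Theorem~\ref{main} with $t=\beta-\epsilon$.
\end{proof}

\begin{Remark}\label{spline}
We shall use some standard properties of the functions $B_m$. They are log-concave and symmetric about $m/2$, and
\[
B_{m+1}(t)=\int_{t-1}^tB_m(u)\,du .
\]
In particular $\max B_m=B_m(m/2)$ does not increase with $m$. We have $\max B_3=3/4$ and $\max B_4=2/3$. For $m\geq3$, the function $B_m$ is continuously differentiable and $B_m'>0$ on $(0,m/2)$. For $m\geq 2$, Fourier inversion gives
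\begin{equation}\label{fourier}
B_m\Bigl(\frac m2-s\Bigr)=\frac1{2\pi}\int_{-\infty}^\infty\Bigl(\frac{\sin(\eta/2)}{\eta/2}\Bigr)^m\cos(s\eta)\,d\eta .
\end{equation}
\end{Remark}

\begin{Lemma}\label{ballot}
For $n\geq3$, the volume of $Q_n$ is at most $3B_{n-2}(n/2-1)$.
\end{Lemma}

\begin{proof}
We use the reflection principle. Regard $a_3,\ldots,a_n$ as independent uniform random variables, and put $s_l=\sum_{i=3}^l(a_i-1/2)$. Then $Q_n$ is the event that $s_l\leq1$ for all $l$.

Outside $Q_n$, let $l$ be the first index with $s_l>1$, so that $s_l\leq3/2$. Replacing $a_i$ by $1-a_i$ for all $i>l$ is a measure-preserving involution of the complement of $Q_n$. It changes $s_n$ into $2s_l-s_n$. It therefore maps the event $\{s_n>2\}$ into $\{s_n\leq1\}\setminus Q_n$. Since $s_n$ is symmetric,
\[
\operatorname{vol}(Q_n)\leq\Pr(s_n\leq1)-\Pr(s_n>2)=\Pr(-2\leq s_n\leq1)\leq3\max B_{n-2}.\qedhere
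\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Since $0<\beta<(n+1)/2$, we have $V'>0$ and $V<2/3$. If $T\neq A_1$, then $\kappa/\mu\leq3/2$, so $\kappa V<\mu$. If $T=A_1$, then $V=\int_{n/2-1}^{n/2}B_n<1/2$ because $n\geq3$. So $\kappa V<\mu$ in this case too.

Let $X$ have $N$ singular points, all of type $T$. Corollary~\ref{cor} with $\epsilon=0$ gives $y=\kappa N/d^n\leq\kappa V/\mu$. For nodes, Theorem~\ref{main}~(2) and Lemma~\ref{ballot} allow us to multiply the right side of (\ref{triangle}) by $\theta$. By log-concavity,
\[
B_{n+1}(\beta-\epsilon)\leq V\exp(-V'\epsilon/V)\leq V-V'\epsilon+\frac{V'^2}{2V}\,\epsilon^2
\qquad(\epsilon\geq0).
\]
In all cases we obtain
\[
\frac{\mu N}{d^n}\leq V-V'\epsilon+\frac C2\,\epsilon^2 .
\]
Taking $\epsilon=V'/C$ proves (1).

For (2), apply Laplace's method to (\ref{fourier}) and to its derivative in $s$. Near $\eta=0$, the $m$-th power in the integrand is $\exp(-m\eta^2/24+O(m\eta^4))$. With $\beta=n/2$, we find
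\[
V\sim\sqrt{\frac6{\pi n}},\qquad V'\sim\frac{6V}n,\qquad\theta\sim3V .
\]
Hence $C\sim6V^2$ and $V'^2/(2C)\sim3/n^2$.
\end{proof}

\section{Examples}

\begin{Example}\label{cusps}
\begin{enumerate}
\item Let $X$ be an integral plane curve whose singular points are $\xi d^2$ ordinary cusps. Then $(\tau_P,\kappa_P,\beta)=(2,3,7/6)$. On $[1,2]$ we have $B_3(t)=3/4-(t-3/2)^2$. For $0\leq\epsilon\leq1/6$, Corollary~\ref{cor} reads
\[
2\xi\leq\frac{23}{36}-\frac23\,\epsilon+\frac{9\xi-2}{2(1-3\xi)}\,\epsilon^2 .
\]
If $\xi\geq2/7$, we may take $\epsilon=2(1-3\xi)/(3(9\xi-2))$. The inequality becomes $216\xi^2-125\xi+18\leq0$. Therefore
\[
\xi\leq\frac{125+\sqrt{73}}{432},
\]
which is the constant found by Langer~\cite{La1}.

\item Let $X\subset\PP^4$ have $\xi d^4$ singular points, all of type $A_2$. Here $\beta=13/6$, and Varchenko's coefficient is $B_5(13/6)/2\approx 0.2663$. Corollary~\ref{cor} with $\epsilon=2(1-3\xi)/3$ gives
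\[
\frac43\,\xi+2\xi^2\leq B_5\Bigl(\frac32+2\xi\Bigr).
\]
Since $B_5'\leq\max B_4=2/3$, the left side minus the right side is strictly increasing for $\xi\geq0$. Both sides equal $11/24$ at $\xi=1/4$. Hence
\[
N_{A_2}(4,d)\leq d^4/4\qquad\text{for every }d.
\]
\end{enumerate}
\end{Example}

\begin{Example}
Let $n\geq3$, and let $X$ have $\xi d^n$ nodes and no other singular points. Corollary~\ref{cor} with $\epsilon=1/2-\xi$ gives
\begin{equation}\label{nodes}
\frac{3\xi+2\xi^2}4\leq B_{n+1}\Bigl(\frac{n-1}2+\xi\Bigr).
\end{equation}
Since $B_{n+1}'\leq\max B_n\leq3/4$, the left side minus the right side is strictly increasing for $\xi\geq0$. So if (\ref{nodes}) fails at $\xi=\xi_n$, then $N_{A_1}(n,d)<\xi_nd^n$ for every $d$. The table lists such values $\xi_n$; the other entries are rounded.
\[
\begin{array}{l|ccccc}
n&4&5&6&7&8\\ \hline
\text{Varchenko's coefficient}&0.4583&0.4380&0.4194&0.4026&0.3874\\
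\xi_n&0.442&0.422&0.406&0.392&0.379\\ \hline
\text{left side of (\ref{nodes}) at }\xi_n&0.42918&0.40554&0.38692&0.37083&0.35607\\
\text{right side of (\ref{nodes}) at }\xi_n&0.42859&0.40549&0.38646&0.37014&0.35572
\end{array}
\]
\end{Example}

\end{document}
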